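\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\N}{\mathscr{N}}
\newcommand{\QQ}{\mathscr{Q}}
\newcommand{\QF}{\mathscr{Q\!F}}
\newcommand{\ML}{\mathscr{M\!L}}
\newcommand{\PML}{\mathbb{P}\!\mathscr{M\!L}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\newcommand{\boldpoint}[1]{\medskip\par\noindent\textbf{#1}}
\newcommand{\sboldpoint}[1]{\smallskip\par\noindent\textbf{#1}}

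\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Grafting, Bending, and Quasi-Fuchsian Holonomy]
{Grafting, Bending, and the Density of Quasi-Fuchsian Holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The complex projective structures on a compact Riemann surface $X$ of
genus $g\geq 2$ form a vector space $P(X)$. Those with quasi-Fuchsian
holonomy make up the Bers slice and infinitely many other islands. We show
that these islands fill a definite proportion of $P(X)$, and that the
structures with indiscrete holonomy do as well. The bounds depend only on
$g$.

This follows from an equidistribution theorem. For every $X$, the pleated
surface of a large random structure in $P(X)$, taken up to change of
marking, has a limiting distribution. The limit is Mirzakhani's measure
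combined with a uniformly random bending cocycle, and is independent of $X$.

We also show that for every $X$, infinitely many of the islands contain no
structure with Fuchsian holonomy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq2$. By a theorem of
Thurston, every complex projective structure on $S$ can be written in exactly
one way as a grafting $\Gr_\lambda Y$, with $Y\in\T(S)$ a hyperbolic surface
and $\lambda\in\ML(S)$ a measured lamination (see \cite{KT}). Its holonomy is
obtained by bending $Y$ along $\lambda$.

Now fix a Riemann surface $X\in\T(S)$. The space $P(X)$ of projective
structures on $X$ is identified with the space $Q(X)$ of holomorphic quadratic
differentials: we let $q$ correspond to the structure whose Schwarzian
derivative, relative to the Fuchsian uniformization, is $-q/2$. Write this
structure as $\Gr_{\lambda(q)}Y(q)$. Its holonomy $\rho(q)$, a point of the
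$\PSL_2(\C)$ character variety $\X(S)$, is the monodromy of the equation
$$u''=\tfrac14\,q\,u .$$

It is a classical problem to determine for which $q$ this monodromy group is
discrete. Let $\QF\subset\X(S)$ be quasi-Fuchsian space, and put
$$K(X)=\{q\mid\rho(q)\text{ has discrete image}\},\qquad
\QF(X)=\{q\mid\rho(q)\in\QF\}.$$
We call the components of $\QF(X)$ \emph{islands}. One of them is the Bers
slice. Goldman's classification \cite{Go2} divides $\QF(X)$ into open sets
$\QF_\gamma(X)$ indexed by integral laminations $\gamma$. By the theorem of
Scannell and Wolf \cite{SW}, each of these contains exactly one structure with
Fuchsian holonomy, its \emph{center}. The discreteness locus was studied in
\cite{ST}; for pictures and a survey see \cite{KSWY}, \cite{D3}.

Dumas described $P(X)$ at infinity. He showed that $\lambda(q)$ and $Y(q)$
converge to antipodal points of $\PML(S)$ \cite{D1}, that these points are the
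horizontal and vertical foliations of the limiting direction of $q$
\cite{D2}, and that limits of $\rho(q)$ are governed by the dual tree
\cite{D4}. In particular he located the centers. They are sparse: a ball of
radius $t$ has volume of order $t^{6g-6}$, and contains on the order of
$t^{3g-3}$ centers. However, limits in a compactification do not detect
discreteness, and these results leave open how much of $P(X)$ lies in $K(X)$.

\boldpoint{Statement of results.} Let $D_t$ be the ball of radius $t$ for any
norm on $Q(X)$, and let $|\cdot|$ denote Lebesgue measure.

\begin{thm}[Positive density]\label{thm:density}
There are constants $0<\delta_g\leq\delta'_g<1$, depending only on $g$, such
that for every $X\in\T(S)$,
$$\delta_g\leq\liminf_{t\to\infty}\frac{|\QF(X)\cap D_t|}{|D_t|}
\leq\limsup_{t\to\infty}\frac{|K(X)\cap D_t|}{|D_t|}\leq\delta'_g .$$
\end{thm}

This is a consequence of our main theorem, which describes the grafting
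coordinates and the holonomy once the marking is forgotten. Let $\Mod(S)$ be
the mapping class group, and define
$$\Theta(q)=(Y(q),[\lambda(q)],\rho(q))\ \in\
\N=\big(\T(S)\times\PML(S)\times\X(S)\big)/\Mod(S).$$
The space $\N$ carries a natural probability measure $\mm$, the distribution
of a \emph{random pleated surface}. To sample it, choose $(Y,[\nu])$ according
to Mirzakhani's measure, choose a bending cocycle for $\nu$ uniformly from the
torus of such cocycles, and record the resulting holonomy (see
\S\ref{sec:periods}).

\begin{thm}[Equidistribution]\label{thm:main}
Let $X\in\T(S)$ and let $m$ be an absolutely continuous probability measure on
$Q(X)$. For every bounded continuous function $F$ on $\N$,
$$\lim_{t\to\infty}\int_{Q(X)}F(\Theta(tq))\,dm(q)=\int_\N F\,d\mm .$$
\end{thm}

On the quasi-Fuchsian locus the limit has a simple formula. For $\rho\in\QF$
let $B(\rho)$ be the Thurston measure of the set of laminations of length at
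most $1$ in the corresponding $3$-manifold. Let $\vol$ be the measure defined
by Goldman's complex symplectic form, normalized as in \S\ref{sec:discrete}.
Let $b_g$ be the Weil--Petersson integral of $B$ over $\T(S)/\Mod(S)$.

\begin{thm}[Quasi-Fuchsian holonomy]\label{thm:qf}
Let $f$ be continuous with compact support on $\QF/\Mod(S)$. For every
$X\in\T(S)$,
$$\lim_{t\to\infty}\frac1{|D_t|}\int_{\QF(X)\cap D_t}f(\rho(q))\,dq
=\frac1{b_g}\int_{\QF/\Mod(S)}f\,B\,d\vol .$$
In Theorem \ref{thm:density} one can take
$\delta_g=b_g^{-1}\int_{\QF/\Mod(S)}B\,d\vol$.
\end{thm}

Thus the monodromy groups arising from a single Riemann surface are dense
among all quasi-Fuchsian groups of its genus. The difference
$\delta'_g-\delta_g$ is the $\mm$-measure of the discrete faithful
representations that are not quasi-Fuchsian. If these have volume zero, then
$\QF(X)$ and $K(X)$ have density exactly $\delta_g$. We do not address that
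question here.

Our last result confirms a feature of the computer pictures.

\begin{thm}[Islands without centers]\label{thm:islands}
For every $X\in\T(S)$, the set $\QF(X)$ has infinitely many bounded components
that contain no structure with Fuchsian holonomy. In particular, some
$\QF_\gamma(X)$ is disconnected.
\end{thm}

\boldpoint{Bending and the antipodal map.} When $q$ has size $R^2$, a fixed
curve has length of order $R$ on $Y(q)$. To locate $Y(q)$ in moduli space one
needs such lengths to an accuracy of about $1/R$, far beyond what the
asymptotic theorems provide. We avoid this difficulty by controlling
derivatives instead of values.

We show that on a small cone in $Q(X)$, all holonomies far from the origin
realize one \emph{fixed} lamination $\nu$. Their shear-bend coordinates are
then holomorphic functions of $q$. The antipodal limit theorem of \cite{D1}
gives the real parts of these functions to leading order, and the Cauchy
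estimates give their derivatives. It follows that the bending is a function of
the shear, and that its derivative is asymptotic to that of the antipodal map
(Theorem \ref{thm:graph}).

Comparisons between holonomy and periods are familiar from the WKB method
\cite{GMN} and from Baba's work on train tracks \cite{Ba1}, \cite{Ba2}. The
use of nearly straight train tracks goes back to Thurston \cite{Th1},
\cite{Th2}.

\boldpoint{Mixing and oscillation.} Mirzakhani's correspondence between
hyperbolic and flat surfaces \cite{Mi} turns dilation of the shear into the
Teichm\"uller flow. Mixing does not apply directly to $P(X)$, which has only
half the dimension of the space of flat surfaces. However, the holonomy does
not depend on $\nu$, so we may average over $\nu$, and this supplies the other
half. The bending cocycle is treated by an oscillatory integral, much as
sections of torus bundles are treated in homogeneous dynamics (compare
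\cite{ElM}).

The closest earlier results concern the transverse family, in which the
holonomy is fixed and $X$ varies. Gupta \cite{Gu} and Baba and Gupta
\cite{BG} showed that such a family has dense image in moduli space.

\boldpoint{Outline of the paper.}
\sboldpoint{Sections \ref{sec:grafting}--\ref{sec:periods}} recall the results
we use on grafting, period coordinates and pleated surfaces, and define $\mm$.
\sboldpoint{Sections \ref{sec:tracks}--\ref{sec:antipodal}} describe $P(X)$ in
shear-bend coordinates.
\sboldpoint{Section \ref{sec:mixing}} contains the two dynamical estimates.
\sboldpoint{Section \ref{sec:mainproof}} combines them to prove Theorem
\ref{thm:main}.
\sboldpoint{Section \ref{sec:discrete}} deduces Theorems \ref{thm:density} and
\ref{thm:qf}.
\sboldpoint{Appendix \ref{sec:islands}}, which is independent of the other
sections, proves Theorem \ref{thm:islands}.

\section{Grafting, pruning, and the Schwarzian}\label{sec:grafting}

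We identify measured foliations with measured laminations. For $q\in Q(X)$ let
$\Lambda(q)$ be its horizontal lamination, so that $\Lambda(-q)$ is the
vertical one. Then $\Lambda(R^2q)=R\Lambda(q)$ and
$i(\Lambda(q),\Lambda(-q))=\|q\|_1$. By \cite{HM}, $\Lambda$ is a
homeomorphism onto $\ML(S)$. We write $\phi_X$ for its inverse, and
$i_X(\lambda)=\Lambda(-\phi_X(\lambda))$ for the \emph{antipodal map}.

By \cite{SW}, for each $\lambda$ there is a unique hyperbolic surface
$\pr_\lambda X$, the \emph{pruning} of $X$, whose grafting along $\lambda$ has
conformal structure $X$. Hence $q\mapsto\lambda(q)$ is a bijection and
$Y(q)=\pr_{\lambda(q)}X$. The holonomy of a projective structure on $S$ is
non-elementary, so it is a smooth point of $\X(S)$, and $\rho(q)$ is
holomorphic in $q$ (see \cite{D3}).

We write $\ell(\lambda,Y)$ for hyperbolic length. For a weighted multicurve
$c$, we write $\ell(c,\rho)$ for the weighted sum of the translation lengths
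of its components in $\HH^3$.

\begin{thm}[Dumas \cite{D1}, \cite{D2}]\label{thm:dumas}
Fix $X\in\T(S)$.
\begin{enumerate}
\item If $\lambda_n\to\infty$ and $[\lambda_n]\to[\lambda]$, then
$\pr_{\lambda_n}X\to[i_X(\lambda)]$ in the Thurston compactification.
\item $\ell(\lambda,\pr_\lambda X)=\|\phi_X(\lambda)\|_1+O(1)$.
\item $\|q-\phi_X(\lambda(q))\|_1=O\big(1+\|\phi_X(\lambda(q))\|_1^{1/2}\big)$.
\end{enumerate}
\end{thm}

We use this in the following form.

\begin{lem}\label{lem:scale}
Suppose that $q_n\to q\neq0$ in $Q(X)$ and $R_n\to\infty$. Put
$\lambda_n=\lambda(R_n^2q_n)$ and $Y_n=Y(R_n^2q_n)$. Then
$$\lambda_n/R_n\to\Lambda(q),\qquad
\ell(\,\cdot\,,Y_n)/R_n\to i(\,\cdot\,,\Lambda(-q))\ \text{ on }\ML(S).$$
\end{lem}

\begin{proof}
The first limit follows from (3). By (1) there are $c_n>0$ with
$c_n\ell(\cdot,Y_n)\to i(\cdot,\Lambda(-q))$. This convergence is locally
uniform on $\ML(S)$, because it comes from convergence of geodesic currents
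\cite{Bo1}. Evaluating at $\lambda_n/R_n$ gives
$c_n\ell(\lambda_n,Y_n)/R_n\to\|q\|_1$. By (2),
$\ell(\lambda_n,Y_n)/R_n^2\to\|q\|_1$. Hence $c_nR_n\to1$.
\end{proof}

\section{Periods and shear-bend coordinates}\label{sec:periods}

Let $\QQ$ be the space of marked quadratic differentials with simple zeros,
the complex structure being allowed to vary. Put $d=6g-6$.

\boldpoint{Boxes.} Triangulate a point of $\QQ$ by saddle connections, and
choose a sign for the period $\int_e\sqrt q$ of each edge $e$. The periods
satisfy one relation, with coefficients $\pm1$, for each triangle. Let $H$ be
the $d$-dimensional space of real solutions, with the supremum norm, and let
$H_\Z$ be the lattice of integer solutions. The period vector $x+iy$ is a
holomorphic local coordinate on $\QQ$, with $x,y\in H$.

A \emph{box} is such a chart of the form $W=V\times V'$, where $V,V'\subset H$
are bounded, open and convex, and the triangles do not degenerate on the
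closure. In a box the vertical lamination depends only on $x$, and the
horizontal lamination only on $y$. This identifies $V$ and $V'$ with open
subsets of $\ML(S)$, and we use the same letters for the laminations. The area
of the flat surface is
$$i(x,y)=\omega(x,y),$$
where $\omega$ is a symplectic form on $H$.

We write $(x,[y])$ for the unit area surface $(x,y/\omega(x,y))$. The
Teichm\"uller flow on the unit area locus $\QQ^1$ is then
$(x,[y])\mapsto(e^sx,[y])$. Changes of coordinates, and mapping classes, are
locally of the form $(x,y)\mapsto(Ax,Ay)$ with $A$ a linear isomorphism
preserving the lattices. Hence the tori $\TT=H/2\pi H_\Z$ form a flat bundle
over $\QQ$.

\begin{lem}\label{lem:transition}
Let $W,W_1$ be boxes, $(x,y)\in W$ and $R\geq1$. Suppose that a mapping class
carries $(Rx,[y])$ into $W_1$. Then the corresponding linear map satisfies
$\|A\|\leq CR$, where $C$ depends only on $W$ and $W_1$.
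\end{lem}

\begin{proof}
An edge of the triangulation of $W_1$ has bounded length, so on the surface
$(x,y)$ it is a saddle connection of length $O(R)$. The triangles of $(x,y)$
range over a compact set of shapes, so it crosses $O(R)$ of them. Developing
these into the plane expresses its period as a signed sum of $O(R)$ edge
periods.
\end{proof}

\boldpoint{Shearing.} Call $\nu\in\ML(S)$ \emph{maximal} if its complementary
regions are ideal triangles. Almost every $\nu$ is maximal. For such $\nu$,
let $\sigma_\nu(Y)\in\ML(S)$ be the horocyclic foliation of $Y\in\T(S)$. Its
leaves cross the spikes of the triangles in horocyclic arcs, and its
transverse measure is length along $\nu$. Thurston \cite{Th2} showed that
$\sigma_\nu$ is a homeomorphism onto the open set of laminations that fill $S$
together with $\nu$. We denote the inverse by $Y_\nu$. From the construction,
\begin{equation}\label{eqn:lipschitz}
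i(\,\cdot\,,\sigma_\nu(Y))\leq\ell(\,\cdot\,,Y),\quad
\text{with equality at }\nu.
\end{equation}

The flat surface with vertical lamination $\sigma_\nu(Y)$ and horizontal
lamination $\nu$ is obtained from $Y$ by collapsing each triangle onto a
tripod. The central region becomes a zero, and the three spikes become its
horizontal separatrices. A horocyclic arc that maps to a point at distance $r$
along a separatrix has length $e^{-r}$.

\begin{thm}[Mirzakhani \cite{Mi}]\label{thm:mirzakhani}
The product of Weil--Petersson and Thurston measure on
$\{(Y,\nu)\mid\ell(\nu,Y)\leq1\}/\Mod(S)$ has finite mass $b_g$. After division
by $b_g$, it is carried by $(Y,\nu)\mapsto(\sigma_\nu(Y),[\nu])$ to the
Masur--Veech probability measure $\mu$ on $\QQ^1/\Mod(S)$.
\end{thm}

The next lemma is a case of a result of Papadopoulos \cite{Pa}.

\begin{lem}\label{lem:horocyclic}
Let $V\times V'$ be a box, let $x\in V$, and let $\nu\in V'$ be maximal. If
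$\ell(\cdot,Y_n)/R_n\to i(\cdot,x)$ on $\ML(S)$, then
$\sigma_\nu(Y_n)/R_n\to x$.
\end{lem}

\begin{proof}
By \eqref{eqn:lipschitz} the sequence is bounded, and any limit $\xi$
satisfies $i(\cdot,\xi)\leq i(\cdot,x)$ with equality at $\nu$. In particular
$i(x,\xi)=0$, so the sum of transverse measures $\xi_s=(1-s)x+s\xi$ is a
measured lamination. It lies in $V$ for small $s>0$. The linear function
$y\mapsto\omega(x,y)-\omega(\xi_s,y)$ is then nonnegative on $V'$ and vanishes
at the interior point $\nu$. It is therefore zero, so $\xi_s=x$ and $\xi=x$.
\end{proof}

\boldpoint{Bending.} Let $\nu\in V'$ be maximal. Each edge of the
triangulation joins two complementary triangles of $\nu$. Evaluating on edges
identifies the space of transverse cocycles for $\nu$ with $H$, and the
integral cocycles with $H_\Z$. With suitable signs, the shear cocycle of
$Y_\nu(Rx)$ is $Rx$ for $x\in V$ and $R>0$; see \cite{Mi}, \cite{CF}. The torus
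$\TT$ is the identity component of the group of $\R/2\pi\Z$-valued cocycles.

\begin{thm}[Bonahon \cite{Bo2}]\label{thm:bonahon}
For each shear cocycle $\xi$ of a hyperbolic surface and each $\beta\in\TT$
there is an equivariant pleated map $\widetilde{Y_\nu(\xi)}\to\HH^3$ with
pleating locus $\nu$ and bending cocycle $\beta$. Let $E_\nu(\xi+i\beta)$ be
its holonomy. Then $E_\nu$ is a biholomorphism onto an open set of conjugacy
classes of representations.
\end{thm}

A pleated map is $1$-Lipschitz, and takes each leaf isometrically to a
geodesic. The holonomy of $\Gr_{t\nu}Y$ is $E_\nu(\sigma_\nu(Y)\pm it\nu)$,
the sign depending on conventions. We regard $E_\nu$ as a map to $\X(S)$. We
will invert it only at non-elementary representations, which are determined up
to conjugacy by their characters.

Give the torus bundle over $\QQ^1/\Mod(S)$ the measure which is $\mu$ on the
base and Haar probability measure on the fibers. We define $\mm$ to be its
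image under the measurable map
$$\Pi(x,[\nu],\beta)=\big(Y_\nu(x),[\nu],E_\nu(x+i\beta)\big)\in\N .$$

\section{Thin train tracks}\label{sec:tracks}

When the shear is large, it can be read from the lengths of finitely many
curves, whatever the bending may be. Call a quadratic differential
\emph{generic} if it has simple zeros and no horizontal or vertical saddle
connection. Almost every $q\in Q(X)$ is generic, since a flat surface has only
countably many saddle connection directions.

\begin{lem}\label{lem:tracks}
Every generic $q_0$ lies in a box $V\times V'$ with the following property.
There are $a>0$ and weighted multicurves $c_1,\dots,c_d\in V'$ forming a basis
of $H$ such that, for $x\in V$, maximal $\nu\in V'$ and large $R$,
$$\ell(c_j,\rho)=R\,\omega(x,c_j)+O(e^{-aR})$$
in each of these cases:
\begin{enumerate}
\item $\rho=E_\nu(Rx+i\beta)$ with $\beta\in\TT$;
\item $\rho$ is the holonomy of $\Gr_{Ry}Y_\nu(Rx)$ with $y\in V'$.
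\end{enumerate}
The estimate is uniform in $x$, $\nu$, $\beta$ and $y$.
\end{lem}

\begin{proof}
Slit the surface $q_0$ along an initial segment of each horizontal separatrix.
The vertical foliation is minimal, so the slits cut its leaves into segments,
which we call ties. Choose the slits so that no tie contains two of their
tips. The ties through the tips divide the surface into rectangles, and
collapsing all ties gives a trivalent train track $\tau$.

This decomposition persists in a small box $V\times V'$ about $q_0$, with all
slits and rectangles of horizontal length at least some $a>0$. In particular
$\tau$ carries every lamination in $V'$. Rational points of $V'$ are weighted
multicurves, and we choose a basis $c_1,\dots,c_d$ among them.

Stretch horizontally by $R$, and pull the decomposition back to $Y=Y_\nu(Rx)$
by the collapsing map. We obtain a train track neighborhood of $\nu$ whose
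ties lie in horocyclic leaves, and whose branches have length at least $aR$.
The lamination meets a tie in a set of length zero. The length of the tie is
therefore $\sum e^{-r}$, summed over its crossings with horizontal
separatrices, where $r$ is the distance along the separatrix from its zero.
The first crossing by a given separatrix has $r\geq aR$, and successive
crossings are at least $aR$ apart. Hence all ties have length
$O(\varepsilon)$, where $\varepsilon=e^{-aR}$.

We use two standard facts. First, disjoint geodesics in $\HH^2$ that come
within $\varepsilon$ of each other stay within $O(\varepsilon)$ for unit time
in both directions. Second, consider a chain of geodesic segments in $\HH^3$,
each of length at least $1$, in which the final tangent vector of each segment
is within $\varepsilon$ of the initial vector of the next. Such a chain stays
within $O(\varepsilon)$ of a geodesic in the unit tangent bundle. If it is
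periodic under an isometry, the translation length differs from the length of
a period by $O(\varepsilon)$ per segment.

Represent a curve or leaf carried by $\tau$ by segments of leaves of $\nu$,
one across each branch that it traverses, joined along ties. By the first
fact, consecutive segments lie on leaves that are $O(\varepsilon)$-close for
unit time. This remains true after applying a pleated map, so the second fact
applies to the images. For $c_j$ the number of segments is bounded. Since
$c_j$ is carried transversely to the vertical foliation, their total weighted
length is $R\,i(c_j,x)=R\,\omega(x,c_j)$. This proves (1).

Taking $\beta=0$ shows that $\ell(c_j,Y)=R\,\omega(x,c_j)+O(\varepsilon)$. It
also shows that every tangent line to a geodesic of $Y$ carried by $\tau$ is
within $O(\varepsilon)$ of a tangent line to $\nu$. By the first fact, the
geodesics of $c_j$ cross the leaves of $y$ at angles $O(\varepsilon)$.

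Now bend $Y$ along $Ry$. A rotation by angle $t$ moves a vector at angle
$O(\varepsilon)$ to its axis by $O(t\varepsilon)$. The image of a component of
$c_j$ is therefore a unit speed curve whose total turning in one period is
$O(\varepsilon\,i(c_j,Ry))=O(R\varepsilon)$. This is immediate for bending
along finitely many geodesics, and passes to the limit that defines bending in
general \cite{EM}. Divide a period into $O(R)$ arcs of length between $2$ and
$3$, and apply the second fact to their chords. We obtain
$\ell(c_j,\rho)=\ell(c_j,Y)+O(R^2\varepsilon)$. After decreasing $a$, this
gives (2).
\end{proof}

\section{Holonomy and the antipodal map}\label{sec:antipodal}

Let $q_0\in Q(X)$ be generic, and let $W=V\times V'$ be the box given by Lemma
\ref{lem:tracks}. Let $U\subset Q(X)$ be a ball about $q_0$ whose closure lies
in $W$. The period map $q\mapsto x(q)+iy(q)$ is holomorphic on $U$, and
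$$y(q)=i_X(x(q)).$$
Its derivative in the direction $\dot q$ is given by the periods of the
holomorphic $1$-form $\dot q/(2\sqrt q)$ on the double cover defined by
$\sqrt q$. A nonzero holomorphic $1$-form cannot have all its periods real, or
all imaginary. Since $\Lambda$ is injective, $x$ and $y$ are therefore
diffeomorphisms from $U$ onto open subsets of $V$ and $V'$.

\begin{thm}\label{thm:graph}
Let $\nu\in y(U)$ be maximal. For all large $R$ there is a holomorphic map
$x_R+iy_R:U\to V+iH$ such that
$$\rho(R^2q)=E_\nu\big(Rx_R(q)+iRy_R(q)\big).$$
As $R\to\infty$ we have $x_R\to x$ uniformly, and $dx_R\to dx$, $dy_R\to dy$
locally uniformly. Moreover, uniformly on $U$,
\begin{equation}\label{eqn:close}
\sigma_\nu(Y(R^2q))=Rx_R(q)+O(e^{-aR}).
\end{equation}
\end{thm}

\begin{proof}
Put $\xi_R(q)=\sigma_\nu(Y(R^2q))/R$. By Lemmas \ref{lem:scale} and
\ref{lem:horocyclic},
$$\xi_R(q)\to x(q),\qquad\lambda(R^2q)/R\to y(q),$$
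uniformly on $\overline U$. For large $R$, case (2) of Lemma \ref{lem:tracks}
therefore gives
\begin{equation}\label{eqn:lengths}
\ell(c_j,\rho(R^2q))=R\,\omega(\xi_R(q),c_j)+O(e^{-aR}).
\end{equation}

Let $U_R$ be the set of $q\in U$ such that $\rho(R^2q)=E_\nu(R\xi+i\beta)$ for
some $\xi\in V$ and $\beta\in\TT$. It is open by Theorem \ref{thm:bonahon}.

For $q\in U_R$, compare case (1) of Lemma \ref{lem:tracks} with
\eqref{eqn:lengths}. Since the $c_j$ form a basis and $\omega$ is
nondegenerate,
\begin{equation}\label{eqn:apriori}
R\xi=R\xi_R(q)+O(e^{-aR}).
\end{equation}
Thus for large $R$ the point $\xi$ lies in a fixed compact subset of $V$. As
$\TT$ is compact and $E_\nu$ is continuous, $U_R$ is closed in $U$.

To see that it is nonempty, define $q_R$ by $\lambda(R^2q_R)=R\nu$. By Theorem
\ref{thm:dumas}(3), $q_R\to\phi_X(\nu)\in U$. The holonomy $\rho(R^2q_R)$ is
$E_\nu(R\xi_R(q_R)\pm iR\nu)$, so $q_R\in U_R$ for large $R$.

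Hence $U_R=U$. Since $U$ is simply connected, the holomorphic map
$q\mapsto E_\nu^{-1}(\rho(R^2q))$ lifts to $RV+iH$. Dividing by $R$ defines
$x_R+iy_R$. Equation \eqref{eqn:apriori} gives \eqref{eqn:close}, and shows
that $x_R\to x$. Finally, uniform convergence of the real parts of holomorphic
functions implies locally uniform convergence of their derivatives.
\end{proof}

\section{Mixing and oscillation}\label{sec:mixing}

We now consider invariant functions on the torus bundle over $\QQ^1$, one
Fourier mode at a time. Fix a box $W=V\times V'$.

\begin{lem}\label{lem:mixing}
Let $G$ be a bounded measurable function on $\QQ^1/\Mod(S)$, and let $P$ be an
absolutely continuous probability measure on $W$. Then
$$\int_WG(Rx,[y])\,dP(x,y)\to\int G\,d\mu\quad\text{as }R\to\infty.$$
\end{lem}

\begin{proof}
The image of $P$ under $(x,y)\mapsto(x,[y])$ has an integrable density with
respect to $\mu$, and the Teichm\"uller flow is mixing \cite{Ma}, \cite{Ve}.
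\end{proof}

Call a box \emph{small} if it is disjoint from its translates by $\Mod(S)$. In
genus two we disregard the hyperelliptic involution, which acts trivially.
Small boxes cover almost all of $\QQ^1$. A \emph{wave} is an invariant function
on the torus bundle which vanishes off the translates of a small box $W_1$,
and is given over $W_1$ by
$$\Psi(x_1,y_1,\beta)=f(x_1,y_1)\,e^{ik(\beta)}.$$
Here $f$ is continuous with compact support in $W_1\cap\QQ^1$, and $k$ is an
integral linear form with $k(y_1)\neq0$ on the support of $f$.

\begin{lem}\label{lem:wave}
For each wave $\Psi$ there is a constant $C=C(\Psi,W)$ with the following
property. Let $\nu\in V'$, let $\Omega\subset V$ be open, and let
$h_R:\Omega\to H$ be $C^1$ maps such that $\|dh_R(x)\,x-\nu\|\leq\epsilon$ on
$\Omega$ for all large $R$. Then for every continuous probability density
$\psi$ with compact support in $\Omega$,
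$$\limsup_{R\to\infty}\Big|\int\psi(x)\,
\Psi\big(Rx,[\nu],Rh_R(x)\big)\,dx\Big|\leq C\epsilon .$$
\end{lem}

\begin{proof}
Write $\Psi_R(x)=\Psi(Rx,[\nu],Rh_R(x))$. Since $\psi$ is uniformly
continuous, the integral changes by $o(1)$ when $\Psi_R(x)$ is replaced by the
average
$$R\int_0^{1/R}\Psi_R(e^sx)\,ds .$$
We bound this average for each $x\in\supp\psi$.

The points $(Re^sx,[\nu])$ form an arc of the Teichm\"uller flow of duration
$1/R$. If the average is nonzero and $R$ is large, a single mapping class
carries the arc into $W_1$, and the image meets $\supp f$. Let $A$ be the
corresponding linear map. Along the arc $f$ is constant up to $o(1)$, and the
phase is
$$\theta(s)=R\,k\big(Ah_R(e^sx)\big).$$
Put $\kappa=R\,k(A\nu)$. By Lemma \ref{lem:transition} and the hypothesis on
$h_R$,
$$\theta'(s)=\kappa+O(\epsilon R^2).$$
At a point of the arc in $\supp f$ we have $y_1=A\nu/(Re^s\omega(x,\nu))$, and
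$|k(y_1)|$ is bounded below. Hence $|\kappa|\geq cR^2$ with $c=c(\Psi,W)>0$.
It follows that
$$R\int_0^{1/R}e^{i\theta}\,ds
=\frac R\kappa\int_0^{1/R}\theta'e^{i\theta}\,ds+O(\epsilon)
=O(1/R)+O(\epsilon).\qedhere$$
\end{proof}

\section{Proof of the main theorem}\label{sec:mainproof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The space $\N$ is locally compact and $\mm$ is a probability measure, so we
may assume that $F$ has compact support and $|F|\leq1$. Fix $\eta>0$. We will
show that every generic $q_0\in Q(X)$ has a neighborhood $U$ such that, for
each continuous probability density $\psi$ with compact support in $U$,
\begin{equation}\label{eqn:goal}
\limsup_{R\to\infty}\Big|I_R-\int F\,d\mm\Big|\leq4\eta,\quad
\text{where }I_R=\int\psi(q)F(\Theta(R^2q))\,dq .
\end{equation}
These neighborhoods cover almost all of $Q(X)$. By a partition of unity and
approximation in $L^1$, the same bound then holds for every probability
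density, and the theorem follows.

\emph{Step 1: Two error functions.} The function $F\circ\Pi$ is bounded,
measurable, and continuous on each fiber. We can therefore find a bounded
measurable function $G$ on $\QQ^1/\Mod(S)$ and waves $\Psi_1,\dots,\Psi_N$
such that
$$e_1=\sup_{\beta}\Big|F\circ\Pi-G-\sum_l\Psi_l\Big|
\quad\text{satisfies}\quad\int e_1\,d\mu<\eta .$$
Indeed, cover most of the base by finitely many disjoint sets lying in small
boxes, and take a Fej\'er sum on each. Then approximate the coefficient of
each nonzero frequency $k$ in $L^1$ by a continuous function supported away
from the null set $k(y_1)=0$. Waves have mean zero on the fibers, so
$|\int G\,d\mu-\int F\,d\mm|\leq\eta$.

Next choose finitely many compact subsets $K_l$ of $\QQ^1$, each in a small
box $W_l$, whose images modulo $\Mod(S)$ are disjoint and have total measure
greater than $1-\eta/4$. For $p=(x_1,[\nu_1])\in K_l$ with $\nu_1$ maximal, put
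$$e_2(p)=\sup\big|F(Y_{\nu_1}(x'),[y'],\rho)
-F(Y_{\nu_1}(x_1),[\nu_1],\rho)\big| .$$
The supremum is over all $\rho\in\X(S)$ and all $(x',y')$ within $\delta$ of
$p$ in the coordinates of $W_l$. Put $e_2=2$ off the images of the $K_l$.
Since $F$ is continuous with compact support and each $Y_{\nu_1}$ is
continuous, $e_2(p)\to0$ as $\delta\to0$. Fix $\delta$ so small that
$\int e_2\,d\mu<\eta$ and the closed $\delta$-neighborhood of each $K_l$ lies
in $W_l$.

Let $W$ be the box about $q_0$ given by Lemma \ref{lem:tracks}. Let
$\epsilon>0$ be small in terms of $W$ and the choices above, and take $U$ as
in \S\ref{sec:antipodal} with $y(U)$ of diameter less than $\epsilon/2$. In
the next two steps we fix a maximal $\nu\in y(U)$, and let $x_R,y_R$ be the
maps of Theorem \ref{thm:graph}.

\emph{Step 2: Replacing the grafting lamination by $\nu$.} We claim that for
large $R$ and all $q\in U$,
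\begin{equation}\label{eqn:replace}
\big|F(\Theta(R^2q))-F\circ\Pi(Rx_R(q),[\nu],Ry_R(q))\big|
\leq e_2(Rx_R(q),[\nu]).
\end{equation}
We may assume that a mapping class carries $(Rx_R(q),[\nu])$ to a point
$p\in K_l$. Let $A$ be its linear map, and put $w=\omega(x_R(q),\nu)$.
Consider the segment, in the coordinates of $W$ after stretching, from
$$\Big(Rx_R(q),\frac{\nu}{Rw}\Big)\quad\text{to}\quad
\Big(\sigma_\nu(Y(R^2q)),\frac{\lambda(R^2q)}{R^2w}\Big).$$
The first coordinate changes by $O(e^{-aR})$, by \eqref{eqn:close}. The second
changes by $O(\epsilon/R)$, by Lemma \ref{lem:scale}. By Lemma
\ref{lem:transition} its image under $A$ has length $O(Re^{-aR}+\epsilon)$,
which is less than $\delta$. The translated segment therefore cannot leave
$W_l$, and it ends within $\delta$ of $p$. Both points of $\N$ in
\eqref{eqn:replace} have holonomy $\rho(R^2q)$, so the claim follows from the
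definition of $e_2$.

\emph{Step 3: Removing the waves.} Let $\tilde\psi(x)\,dx$ be the image of
$\psi(q)\,dq$ under $q\mapsto x(q)$. Since $x_R\to x$ locally in $C^1$, the
image of $\psi\,dq$ under $x_R$ converges to $\tilde\psi\,dx$ in total
variation. Moreover $h_R=y_R\circ x_R^{-1}$ is defined on a fixed neighborhood
$\Omega$ of $\supp\tilde\psi$, and $dh_R\to di_X$ uniformly there. The
antipodal map is homogeneous of degree one, so
$$dh_R(x)\,x\ \longrightarrow\ di_X(x)\,x=i_X(x)\in y(U).$$
Thus the hypothesis of Lemma \ref{lem:wave} holds. If $\epsilon$ is small
enough, the waves $\Psi_l$ together contribute at most $\eta+o(1)$. Combining
this with \eqref{eqn:replace} and the definition of $e_1$ gives
\begin{equation}\label{eqn:fixednu}
\Big|I_R-\int\tilde\psi(x)\,G(Rx,[\nu])\,dx\Big|
\leq\int\tilde\psi(x)\,(e_1+e_2)(Rx,[\nu])\,dx+\eta+o(1).
\end{equation}

\emph{Step 4: Averaging over $\nu$.} The number $I_R$ does not depend on
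$\nu$, and \eqref{eqn:fixednu} holds for almost every $\nu$ in the open set
$y(U)$. The $o(1)$ term need not be uniform in $\nu$. However, the other terms
are bounded and measurable, so we may average over $\nu\in y(U)$ by dominated
convergence. Applying Lemma \ref{lem:mixing} to $G$ and to $e_1+e_2$, we
obtain
$$\limsup_{R\to\infty}\Big|I_R-\int G\,d\mu\Big|
\leq\int(e_1+e_2)\,d\mu+\eta\leq3\eta .$$
This proves \eqref{eqn:goal}.
\end{proof}

\section{The discreteness locus}\label{sec:discrete}

We first normalize the volume. Goldman's holomorphic symplectic form on
$\X(S)$ restricts on $\T(S)$ to a multiple of the Weil--Petersson form
\cite{Go1}. In shear coordinates the latter is a fixed multiple of $\omega$
\cite{SB}. By analytic continuation, Goldman's form is a fixed multiple of the
complexification of $\omega$ in every chart $E_\nu$. The covolume of $H_\Z$
with respect to $\omega$ is the same in all boxes, since $\QQ$ is connected.

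We may therefore scale the product of the holomorphic volume form with its
conjugate so that, in every chart $E_\nu$, it is Weil--Petersson measure times
Haar probability measure. This is the measure $\vol$.

\begin{proof}[Proof of Theorem \ref{thm:qf}]
Lift $f$ to $\QF$ and extend it by zero to $\X(S)$. The groups in its support
are uniformly quasiconformally conjugate to Fuchsian groups, and this property
passes to limits. The extension is therefore continuous, and Theorem
\ref{thm:main} shows that the limit in question is $\int f\,d\mm$.

A quasi-Fuchsian representation $\rho$ realizes every lamination \cite{Th1}.
Since $\QF$ is connected, it lies in the image of $E_\nu$ for every maximal
$\nu$. The length of $\nu$ on the pleated surface is its length
$\ell(\nu,\rho)$ in the $3$-manifold. By Theorem \ref{thm:mirzakhani} and the
normalization of $\vol$,
$$\int f\,d\mm
=\frac1{b_g}\int_{\{(\rho,\nu)\,\mid\,\ell(\nu,\rho)\leq1\}/\Mod(S)}
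f(\rho)\,d\vol(\rho)\,d\nu
=\frac1{b_g}\int_{\QF/\Mod(S)}fB\,d\vol .$$
The same computation shows that $\{\rho\in\QF\}$ has $\mm$-measure
$\delta_g=b_g^{-1}\int B\,d\vol$. This is the constant used in the next proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
Under weak convergence, the lower limit of the measures of an open set is at
least its limiting measure. Since $\QF$ is open, Theorem \ref{thm:main} gives
the lower bound $\delta_g$. It is positive because $B>0$.

Let $\mathscr I\subset\X(S)$ be the set of non-elementary representations with
indiscrete image. It is invariant under $\Mod(S)$, and it is open by
\cite{JK}. The upper bound thus holds with
$\delta'_g=1-\mm\{\rho\in\mathscr I\}$.

To see that $\delta'_g<1$, it suffices to show that the open set
$E_\nu^{-1}(\mathscr I)$ is nonempty for each maximal $\nu$. Consider the
complex earthquake $z\mapsto E_\nu(\sigma_\nu(Y)+z\nu)$, defined for all
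$z\in\C$. Its values are holonomies of projective structures or their complex
conjugates, so they are non-elementary. The squared trace of a simple closed
curve is an entire function of $z$, and it is not constant on $\R$ \cite{Ke}.
By Picard's theorem the curve is elliptic of infinite order for some $z$, as
required.
\end{proof}

In each chart $E_\nu$, the elementary representations and the unfaithful ones
lie in a countable union of proper real analytic subsets. Hence $\delta'_g$ is
the $\mm$-measure of the discrete faithful representations, as stated in the
introduction.

\appendix

\section{Islands without Fuchsian centers}\label{sec:islands}

We construct islands on which the curves of a pants decomposition are short
and have nearly imaginary complex length. The construction is suggested by the
wrapping phenomenon of \cite{AC}, \cite{Mc}, by Bromberg's model near a cusp
\cite{Br}, and by the disconnected linear slices of \cite{KY}.

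\boldpoint{Short pants curves.} Put $n=3g-3$. Fix a pants decomposition
$a_1,\dots,a_n$ in which each $a_j$ borders two different pairs of pants. Let
$b_j$ be a simple closed curve that crosses $a_j$ twice and misses the other
pants curves.

We use complex Fenchel--Nielsen coordinates $(L,t)$ \cite{Ko}, \cite{Ta}, with
$|L_j|<r$ for a small $r<1$, $\re L_j>0$, and $t_j\in\C/2\pi i\Z$. They
parameterize the representations whose pants groups lift to $\SL_2(\C)$ with
boundary traces $-2\cosh(L_j/2)$. The Dehn twist about $a_j$ adds $L_j$ to
$t_j$. With a suitable origin for $t_j$,
\begin{equation}\label{eqn:fn}
\tr b_j=M_j(L)\,\frac{\cosh^2(t_j/2)}{L_j^2}+N_j(L),
\end{equation}
where $M_j$ and $N_j$ are holomorphic near $0$, with $M_j(0)=-64$ and
$N_j(0)=2$.

Indeed, let $c=\cosh(L_j/2)$, and let $c_1,c_4$ and $c_2,c_3$ be the
corresponding quantities for the other boundary curves of the two pants.
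Hexagon trigonometry \cite[\S3.3]{Bu} and analytic continuation give
$$-\tfrac12(c^2-1)\tr b_j=c_1c_2+c_3c_4+c(c_1c_3+c_2c_4)
+\sqrt{P_{14}P_{23}}\,\cosh t_j ,$$
where $P_{kl}=c^2+c_k^2+c_l^2+2cc_kc_l-1$. At $c=1$, the constant term and the
square root both equal $(c_1+c_4)(c_2+c_3)$, and \eqref{eqn:fn} follows.

Define
$$s_j=\frac{\im L_j}{\re L_j},\qquad
\beta_j=\im t_j-s_j\re t_j\in\R/2\pi\Z .$$

\begin{lem}\label{lem:barrier}
If $r$ is small enough, there is a constant $C_0$ such that every
quasi-Fuchsian point $(L,t)$ satisfies $\beta_j\neq\pi$ and
$|s_jL_j|\leq C_0$ for all $j$.
\end{lem}

\begin{proof}
We claim that there are $r,\kappa>0$ such that $\zeta=(t_j-\pi i)/L_j$
satisfies $|\im\zeta|\geq\kappa$ for every lift of $t_j$ to $\C$. This
suffices, because
$$\im\zeta=(\beta_j-\pi)\,\frac{\re L_j}{|L_j|^2},$$
and some lift has $|\beta_j-\pi|\leq\pi$; thus we may take $C_0=\pi/\kappa$.

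If the claim fails, there is a sequence with $L\to0$ and $\im\zeta\to0$. After
applying Dehn twists, we may assume that $\zeta$ tends to a real number
$\zeta_0$. By \eqref{eqn:fn}, $\tr b_j\to2+16\zeta_0^2$. The same formula with
$\zeta_0+\frac12$ holds for the half twist of $b_j$. These two traces, with
those of the pants curves, generate the trace ring of the four-holed sphere
containing $a_j$.

Hence the restrictions to this subsurface converge, up to conjugacy, to a
representation with real character. Its pants subgroups are thrice-punctured
sphere groups, so it lies in $\PSL_2(\R)$. It is discrete and faithful by
\cite{Jo}. But then it contains a lattice as a subgroup of infinite index,
which is impossible.
\end{proof}

\begin{lem}\label{lem:seed}
There is a quasi-Fuchsian point $(L^0,t^0)$ with $|L_j^0|<r/2$ and
$|s^0_j|>2C_0/r$ for all $j$.
\end{lem}

\begin{proof}
We use the sequence of Kerckhoff and Thurston \cite{KeT}. Let $D$ be the
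product of the Dehn twists about the $a_j$, and consider the quasi-Fuchsian
groups with conformal boundary $(X,D^kX)$. A subsequence converges to a
discrete faithful representation. By Bers' inequality, the traces of $b_j$ and
$D^kb_j$ are bounded.

If $a_j$ were loxodromic in the limit, the traces of $D^kb_j$ would grow
exponentially, the pants groups being irreducible. So $a_j$ is parabolic in
the limit and $L\to0$. Now \eqref{eqn:fn} shows that both $t_j$ and
$t_j\pm kL_j$ are within $O(|L_j|)$ of $\pi i+2\pi i\Z$, the sign depending on
conventions. Thus $k\re L_j=O(|L_j|)$ and $|s_j|\to\infty$.
\end{proof}

\boldpoint{Polydisks near a Strebel ray.} Let $\Delta\subset\C^n$ be the unit
polydisk.

\begin{lem}\label{lem:polydisk}
There are $w_j>0$ and holomorphic embeddings $\iota_R:\Delta\to Q(X)$, whose
images leave every compact set as $R\to\infty$, with the following property.
For suitable lifts of $\rho(\iota_R(z))$ to $\SL_2(\C)$, uniformly on $\Delta$,
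$$\tr a_j\to-2\cosh(z_j/2),\qquad\tfrac1R\log|\tr b_j|\to w_j .$$
\end{lem}

\begin{proof}
Let $q_0\in Q(X)$ have vertical lamination $\sum w_ja_j$ with all $w_j>0$. The
periods $p_j(q)=\int_{a_j}\sqrt q$ along the cores of its cylinders are
holomorphic near $q_0$. Wherever they are all imaginary, $q$ is again a
Jenkins--Strebel differential of the same type. Such a differential is
determined by its circumferences \cite[\S20]{St}, so $p=(p_j)$ is a finite map
near $q_0$. Its critical values contain no open subset of $i\R^n$. After
changing the $w_j$ slightly, we may therefore assume that $p$ is a local
biholomorphism at $q_0$.

Choose integers $m_j=Rp_j(q_0)/(2\pi i)+O(1)$. Set $\iota_R(z)=R^2q$, where
$q=q_0+O(1/R)$ is defined by
$$Rp_j(q)=2\pi im_j+z_j .$$
A choice of spin structure lifts the monodromy of $u''=\frac14R^2qu$ to
$\SL_2(\C)$. In a natural coordinate for $q$ on the $j$th cylinder, the
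equation becomes $u''=(R^2/4+O(1))u$. The solutions of the unperturbed
equation are bounded along a core geodesic, so variation of constants gives
$\tr a_j=\pm2\cosh(Rp_j(q)/2)+O(1/R)$ with a fixed sign. The right choice of
parity for $m_j$ gives the first limit.

For the second, write the equation as a system for $(u,u'/R)$ in finitely many
charts. The transport matrix $T$ along a fixed path $\alpha$ satisfies the
standard estimate
\begin{equation}\label{eqn:wkb}
\log\|T\|\leq\frac R2\int_\alpha|\re\sqrt{q_0}|+o(R),
\end{equation}
with equality when $\alpha$ is horizontal. Indeed, away from the zeros the
system is diagonal, with entries $\pm\frac R2\sqrt{q_0}$, up to a bounded term.
Gronwall's inequality gives the upper bound, and an invariant cone gives the
lower bound. Arcs of total length $\epsilon$ near the zeros contribute only
$O(\epsilon R)$.

Each pair of pants has a spine made of vertical saddle connections. Choose
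basepoints on the two spines adjacent to $a_j$, joined by a horizontal segment
of length $w_j$. By \eqref{eqn:wkb}, the generators of each pants group have
norm $e^{o(R)}$ at its basepoint. By the first limit, their characters lie in
a compact set of irreducible characters. They can thus be conjugated to
bounded matrices. The conjugating matrices have norm $e^{o(R)}$, because words
of length at most two in an irreducible pair span all $2\times2$ matrices.

We obtain bounded generating pairs $(A,J)$ and $(A',J')$ for the two pants
groups, where $A$ and $A'$ represent $a_j$, and a matrix $T\in\SL_2(\C)$ with
$$AT=TA',\qquad\log\|T\|=\tfrac12Rw_j+o(R),\qquad
\tr b_j=\tr(JTJ'T^{-1}).$$
Pass to a subsequence along which the bounded matrices and $T/\|T\|$ converge.
The last limit has rank one. Its image is spanned by an eigenvector $v$ of
$A$, and its kernel by an eigenvector $v'$ of $A'$. Then $\tr b_j/\|T\|^2$
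tends to a nonzero multiple of $\det(v,Jv)\det(v',J'v')$, which is nonzero by
irreducibility. This gives the second limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:islands}]
Identify $\Delta$ with its image under $\iota_R$, for large $R$. By Lemma
\ref{lem:polydisk} we can write $\tr b_j=e^{\varphi_j}$, with $\varphi_j$
holomorphic and $\re\varphi_j=w_jR+o(R)$. Hence $d\varphi_j=o(R)$ on compact
subsets of $\Delta$.

We first find a quasi-Fuchsian point. Near $z=L^0$ the map $z\mapsto L$
converges to the identity, so we may use $L$ as a coordinate there. By
\eqref{eqn:fn}, a holomorphic lift of $t_j$ satisfies
$\pm t_j=\varphi_j+O(1)$. Thus $|\re t_j|=w_jR+o(R)$ and $dt_j=o(R)$. Choose
integers $k_j,l_j$ with
$$t_j(L^0)-t^0_j-k_jL^0_j-2\pi il_j=O(1).$$
Then $|k_j|$ is comparable to $R$, and near $L^0$,
$$\big(t_j(L)-t^0_j-k_jL_j-2\pi il_j\big)/k_j\ \longrightarrow\ L^0_j-L_j$$
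uniformly. These $n$ functions therefore have a common zero $L^R\to L^0$. The
holonomy there differs by Dehn twists from $(L^R,t^0)$, so it is
quasi-Fuchsian for large $R$.

Now consider any path in $\QF(X)$ that starts at this point and stays in
$\Delta'=\{z\mid|z_j|\leq3r/4\text{ for all }j\}$. Along it the $a_j$ are
loxodromic and $L_j=\pm z_j+o(1)$, so the coordinates $(L,t)$ are defined and
continuous. By Lemma \ref{lem:barrier} we can lift $t_j$ continuously to $\C$
so that
\begin{equation}\label{eqn:strip}
|\im t_j-s_j\re t_j|<\pi
\end{equation}
on the whole path. At the initial point,
\begin{equation}\label{eqn:conserved}
|\im t_j|=|s_j^0|\,w_jR+o(R).
\end{equation}

We claim that \eqref{eqn:conserved} persists, with an error independent of the
path. As long as $|\im t_j|>\pi$, \eqref{eqn:strip} shows that $\re t_j\neq0$.
Let $\pm$ be its sign, and write \eqref{eqn:fn} as
$$\tfrac14\,e^{\pm t_j}(1+e^{\mp t_j})^2
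=L_j^2\,e^{\varphi_j}\,\frac{1-N_je^{-\varphi_j}}{M_j}.$$
Both $1+e^{\mp t_j}$ and $L_j$ lie in the right half-plane, and the last
factor is close to $-1/64$. Comparing continuous arguments, we see that
$\pm\im t_j-\im\varphi_j$ varies by a bounded amount. So $\im t_j$ varies by
$o(R)$, the condition $|\im t_j|>\pi$ never fails, and the claim follows.

Equation \eqref{eqn:fn} also gives $|\re t_j|\leq w_jR+o(R)$. With
\eqref{eqn:strip} and \eqref{eqn:conserved}, this shows that
$$|s_j|\geq|s^0_j|-o(1)>2C_0/r$$
along the path. By Lemma \ref{lem:barrier} we then have $|L_j|<r/2$, so the
path never reaches the boundary of $\Delta'$.

Hence the whole island lies in $\Delta'$. On it $s_j\neq0$, so it contains no
Fuchsian point. Letting $R\to\infty$ produces infinitely many such islands.
Each lies in some $\QF_\gamma(X)$, which also contains a center and is
therefore disconnected.
\end{proof}

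\end{document}
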